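\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newenvironment{ro}{\begin{enumerate}[\upshape (i)]}{\end{enumerate}}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Af}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Db}{\mathbf D^b}
\newcommand{\R}{\mathbf R}
\newcommand{\LL}{\mathbf L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
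\newcommand{\cQ}{\mathcal Q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sB}{\mathsf B}
\newcommand{\sT}{\mathsf T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sY}{\mathsf Y}
\newcommand{\be}{\mathbf e}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\la}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{The Bondal--Orlov localization conjecture fails for fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bondal and Orlov conjectured that, for a resolution of rational singularities, derived pushforward is a Verdier localization of bounded derived categories. This has recently been proved in dimensions up to three. We show that three is the exact bound: in dimension four, and in every higher dimension, there is an isolated rational singularity all of whose resolutions violate the conjecture.

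The obstruction is a functor with coefficients in a noncommutative radical ring. To make it fit on a fourfold we prove a realization theorem for nonreduced exceptional fibres, whose hypothesis is a bound on a log canonical threshold. We apply it to a projective scheme built from the 3-manifold $\mathbb{RP}^3\#\mathbb{RP}^3\#\mathbb{RP}^3$.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Executive summary}

Let $X$ be a complex variety with rational singularities and let $\pi:Y\la X$ be a resolution. Pushforward of bounded complexes of coherent sheaves induces a functor
\[
\overline\pi:\Db(Y)/\Ker(\R\pi_*)\la\Db(X).
\]
The localization conjecture of Bondal and Orlov~\cite[\S5]{BO}, see also \cite[Conjecture~1.9]{Efimov}, predicts that $\overline\pi$ is an equivalence. It is true when $\dim X\le3$, by Shen and Sun~\cite{SS} for projective resolutions of quasi-projective varieties and by Lank~\cite[Theorem~1.4]{Lank} in general. This leaves fourfolds as the first case to decide.

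\begin{theorem}\label{main}
For every $n\ge4$ there is a normal affine complex variety $X$ of dimension $n$, with a single singular point, such that
\begin{ro}
\item the singularity is rational;
\item for every resolution $\pi:Y\la X$, the functor $\overline\pi$ is neither faithful nor full.
\end{ro}
\end{theorem}

Thus the conjecture holds in dimension $n$ if and only if $n\le3$. Since faithfulness fails, allowing direct summands does not save it. The positive results just quoted apply whenever the fibres of $\pi$ have dimension at most two, and the case $n=4$ shows that this bound is also the best possible.

\section{Introduction}

We start with what the literature says. Bondal, Kapranov and Schechtman~\cite[Theorem~2.14]{BKS} treated fibres of dimension one, and the passage to dimension two is the work cited above. In arbitrary dimension, Efimov~\cite[Theorem~1.10]{Efimov} proved the conjecture up to direct summands for certain blow-ups, assuming that the powers of the exceptional ideal have no higher direct images; see also Kuznetsov and Shinder~\cite[\S5]{KS}. Pavic and Shinder~\cite[Theorem~2.30]{PS} proved it for quotient singularities, and Lank~\cite[Corollary~1.3]{Lank} for all singularities of klt type. For general rational singularities, Mauri and Shinder~\cite[Theorem~1.2]{MS} showed that the image of $\R\pi_*$ generates $\Db(X)$.

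In our examples the first infinitesimal neighbourhoods of the exceptional fibre do have higher cohomology. It cancels in the end, as it must for a rational singularity, and everything depends on how the cancellation interacts with cup products. We therefore need to prescribe a nonreduced fibre, and to do so inside a fourfold. Here is the class of schemes we can handle.

\begin{defin}\label{thin}
A scheme $T$ of finite type over $\CC$ is \emph{thin} if its analytic germ at every closed point is isomorphic to the germ at the origin of some $V(\fa)\subset\Af^e$, with $e\geq4$, where
\begin{ro}
\item $\fa$ is an integrally closed monomial ideal;
\item $\fa$ contains $e-3$ monomials in pairwise disjoint sets of variables, at least $e-4$ of which are squarefree.
\end{ro}
\end{defin}

A thin scheme need not embed in a smooth fourfold, even locally. Nevertheless Lemmas~\ref{cut} and \ref{cone} will give

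\begin{theorem}\label{realize}
Let $T$ be a connected, thin projective scheme with $H^{>0}(T,\cO_T)=0$, and let $n\ge4$. There is an isolated rational singularity $x\in X$ of dimension $n$, a projective birational morphism $Y\la X$ from a variety with rational singularities, an effective Cartier divisor $E\subset Y$ whose support is the fibre over $x$, and a morphism $p:E\la T$ with $\R p_*\cO_E=\cO_T$.
\end{theorem}

\begin{remark}\label{plan}
The rest of the argument runs as follows. In \S\ref{Stwist} we produce a graded algebra $\Lambda$, obeying Nakayama's lemma, with a nonzero element $\eta$ satisfying $\eta=\lambda\eta^3\rho$. A Maurer--Cartan element with coefficients in $\Lambda$ deforms the functor of global cohomology, and by Nakayama's lemma the deformed functor still kills $\Ker(\R\pi_*)$. In \S\S\ref{Stop}--\ref{ST} we construct a thin scheme whose cohomology encodes the equation for $\eta$, broken into quadratic steps. In \S\ref{Send} this yields a deformed functor which detects a morphism killed by $\R\pi_*$.

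Some of the quadratic steps are identities in $H^3$, which for a fourfold is the top cohomology of the fibre. The main difficulty is to realize them without leaving behind any class in $H^3(\cO)$, and without losing thinness. The 3-manifold of the abstract is there for this purpose.
\end{remark}

\begin{remark}
Several ideas are borrowed. The equation for $\eta$ is a variant of the equation $x=yx^2y$ in the simple radical ring of S\k{a}siada and Cohn~\cite{SC}. Using Nakayama's lemma to show that a kernel has too few small objects goes back to Keller's counterexample~\cite{Keller} to the generalized smashing conjecture. Theorem~\ref{realize} is a nonreduced version of constructions of Koll\'ar: he passes general hypersurfaces through a normal crossing variety in~\cite{Kollar11}, and makes its normal bundle negative by a blow-up in~\cite[\S3]{Kollar14}. We also use his theorem on dual complexes, see Reminder~\ref{kollar}.
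\end{remark}

\begin{remark}
By Lank's theorem our singularities are not of klt type, and in particular not Gorenstein. We do not decide whether $\R\pi_*$ is essentially surjective for them.
\end{remark}

\section{Notation}

Schemes are separated and of finite type over $\CC$. We write $\Db(Z)$ for the bounded derived category of coherent sheaves on $Z$, and $H^*(Z,G)$ or $H^*(G)$ for hypercohomology. The nilradical of $\cO_Z$ is $\fn_Z$, or just $\fn$. A resolution is a proper birational morphism from a smooth variety, and ``snc'' means simple normal crossing. Tensor products of graded algebras follow the sign rule $(\alpha\otimes P)(\beta\otimes Q)=(-1)^{|P||\beta|}\alpha\beta\otimes PQ$.

The standard basis of $\CC^5$ is $\be_1,\dots,\be_5$, and $e_{jl}$ is the matrix unit taking $\be_l$ to $\be_j$. The Grassmannian of planes in $\CC^5$ is $\Gr$. A subcomplex of a simplicial complex is \emph{full} if it contains every simplex whose vertices it contains.

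\section{Formal reductions}

\begin{defin}
A morphism $f:G\la G'$ in $\Db(Z)$ is \emph{negligible} if $H^i(Z,G)=0$ for $i>0$ and $H^i(Z,G')=0$ for $i\le0$. It is \emph{persistent} if it factors through no $G_0\in\Db(Z)$ with $H^*(Z,G_0)=0$.
\end{defin}

\begin{remark}\label{enough}
Suppose $\pi:Y\la X$ is proper and $X$ is affine. If $f$ is negligible then $\R\pi_*f$ goes from $\mathbf D^{\le0}$ to $\mathbf D^{\ge1}$, and vanishes. To be persistent means exactly to be nonzero in $\Db(Y)/\Ker(\R\pi_*)$. Hence a morphism with both properties shows that $\overline\pi$ is not faithful.

It also shows that $\overline\pi$ is not full. Complete $f$ to a triangle $G''\stackrel g\la G\stackrel f\la G'$. Then $\overline\pi(g)$ has a right inverse. If this were of the form $\overline\pi(h)$, then $gh$ would be invertible, as $\overline\pi$ kills no nonzero object. Since $fg=0$ this would force $f=0$ in the quotient.
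\end{remark}

\begin{lemma}\label{lift}
Let $q:Z'\la Z$ be proper, with $\R q_*\cO_{Z'}=\cO_Z$, and let $f:G\la G'$ be negligible in $\Db(Z)$. There is a negligible $f_1:G_1\la G'_1$ in $\Db(Z')$ such that $f$ factors as
\[
G\la\R q_*G_1\xrightarrow{\ \R q_*f_1\ }\R q_*G'_1\la G'.
\]
In particular, if $f$ is persistent then so is $f_1$.
\end{lemma}

\begin{proof}
Let $q^!$ be the right adjoint of $\R q_*$. The complexes $\LL q^*G$ and $q^!G'$ have coherent cohomology; the first is bounded above and the second is bounded below~\cite{RD}. By the projection formula $G\cong\R q_*\LL q^*G$. So $f$ corresponds to a map $\tilde f:\LL q^*G\la q^!G'$, and factors through $\R q_*\tilde f$. Moreover $H^*(\LL q^*G)=H^*(G)$, and $H^*(q^!G')=\Hom^*(\R q_*\cO_{Z'},G')=H^*(G')$.

For $N\gg0$ the map $\tilde f$ factors through a map $f_1:\tau^{\ge-N}\LL q^*G\la\tau^{\le N}q^!G'$. As $Z'$ has finite cohomological dimension, for $N\gg0$ the first truncation does not change $H^{>0}$ and the second does not change $H^{\le0}$.
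\end{proof}

\begin{lemma}\label{anyres}
Let $Y\la X$ be a proper birational morphism of varieties. Suppose $Y$ has rational singularities and carries a negligible, persistent morphism. Then every resolution $Y'$ of $X$ carries one too.
\end{lemma}

\begin{proof}
Choose a resolution $Y''$ of $X$ which maps to $Y$ and has a map $q:Y''\la Y'$. Lemma~\ref{lift} gives a negligible, persistent $f''$ on $Y''$. The morphism $f'=\R q_*f''$ is negligible. Since $Y'$ is smooth, $\LL q^*$ preserves bounded complexes and their global cohomology, and the cone of the counit $\LL q^*\R q_*G\la G$ has no global cohomology. Thus $\LL q^*f'$ is isomorphic to $f''$ in the quotient of $\Db(Y'')$ by the objects without cohomology. So $\LL q^*f'$ is persistent, and therefore $f'$ is.
\end{proof}

\section{Twisting cohomology by a radical ring}\label{Stwist}

\begin{lemma}\label{ring}
There is a $\mathbb Z$-graded $\CC$-algebra $\Lambda=\CC\oplus\Lambda_+$, with $\Lambda_+$ a graded ideal, such that
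\begin{ro}
\item a degree zero endomorphism of a finitely generated free graded $\Lambda$-module is invertible if it is the identity modulo $\Lambda_+$;
\item there are $\lambda,\rho\in\Lambda_+^1$ and $\eta\in\Lambda_+^{-1}$ with $\eta=\lambda\eta^3\rho$ and $\eta\ne0$.
\end{ro}
\end{lemma}

\begin{proof}
Let $\mathfrak B$ be the quotient of $\prod_{m\ge1}\Mat_m(\CC[[\varepsilon]])$ by the ideal of sequences of bounded rank. Let $\beta$ be a central variable of degree $1$, put $\Lambda_+=\varepsilon\mathfrak B[\beta,\beta^{-1}]$, and adjoin a unit to get $\Lambda$. After conjugating by a diagonal matrix of powers of $\beta$, an endomorphism as in (i) is a matrix $1+\varepsilon N$ over $\mathfrak B$. It has an inverse of the same form, since this is true over $\CC[[\varepsilon]]$.

Define $m\times m$ matrices by their action on a basis $u_1,\dots,u_m$, where $u_0=u_{m+1}=0$:
\[
\eta_mu_j=\varepsilon^{3^j-1}u_j,\qquad\lambda_mu_j=\varepsilon u_{j+1},\qquad\rho_mu_j=\varepsilon u_{j-1}.
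\]
Then $\eta_m$ has rank $m$, while $\eta_m-\lambda_m\eta_m^3\rho_m$ kills $u_2,\dots,u_m$ and has rank $1$. Take $\eta=(\eta_m)\beta^{-1}$, $\lambda=(\lambda_m)\beta$ and $\rho=(\rho_m)\beta$.
\end{proof}

\begin{reminder}
Write $C^\bullet(Z,-)$ for the global sections of the cosimplicial Godement resolution~\cite[II.6]{Godement}. This is an exact functor which computes cohomology, and it has associative cup products. For $p:Z'\la Z$ there are natural maps $C^\bullet(Z,p_*G)\la C^\bullet(Z',G)$ compatible with products, and they are isomorphisms if $p$ is a closed immersion.
\end{reminder}

\begin{defin}
A \emph{twist} on a projective scheme $Z$ is an element $\xi$ of degree $1$ in $C^\bullet(Z,\fn)\otimes\Mat_5(\Lambda_+)$ with $d\xi+\xi^2=0$. For a bounded complex $G$ of quasicoherent sheaves, let $C_\xi(G)$ be the dg right $\Lambda$-module $C^\bullet(Z,G)\otimes\Lambda^5$ with differential $d+\xi$. Let $\Psi_\xi(G)$ be its cohomology.
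\end{defin}

The functor $C_\xi$ is exact and commutes with mapping cones, so it takes bounded exact complexes to acyclic modules. Hence $\Psi_\xi$ is a cohomological functor on the bounded derived category. Twists pull back along morphisms of schemes.

\begin{lemma}\label{psi}
Let $\xi$ be a twist on $Z$.
\begin{ro}
\item If $G\in\Db(Z)$ has $H^*(Z,G)=0$ then $\Psi_\xi(G)=0$.
\item If $p:Z'\la Z$ is a morphism of projective schemes then $\Psi_{p^*\xi}\cong\Psi_\xi\circ\R p_*$.
\end{ro}
\end{lemma}

\begin{proof}
(i) Represent $G$ by a bounded complex of coherent sheaves and filter it by the $\fn^jG$. On the quotients $\xi$ acts by zero. So $C_\xi(G)$ has a finite filtration whose quotients are the untwisted modules $C^\bullet(Z,\fn^jG/\fn^{j+1}G)\otimes\Lambda^5$. These are free as graded modules, and each is homotopy equivalent to a finite sum of shifts of $\Lambda$. Hence $C_\xi(G)$ is homotopy equivalent to a dg module $N$ which is free and finitely generated as a graded module.

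Now $N\otimes_\Lambda\CC$ is homotopy equivalent to $C_\xi(G)\otimes_\Lambda\CC=C^\bullet(Z,G)^5$, which is contractible. Lift a contraction to a $\Lambda$-linear map $h:N\la N$ of degree $-1$. By Lemma~\ref{ring}(i) the null-homotopic map $dh+hd$ is invertible, so $N$ is acyclic.

(ii) Let $\check G$ be the alternating \v Cech resolution of $G$ for a finite affine cover of $Z'$, so that $p_*\check G$ represents $\R p_*G$. We have natural maps
\[
C_\xi(p_*\check G)\la C_{p^*\xi}(\check G)\longleftarrow C_{p^*\xi}(G)
\]
between functors exact in $G$. To prove them quasi-isomorphisms we may therefore assume $\fn_{Z'}G=0$. Then the twists act by zero on all three terms, and the assertion is standard.
\end{proof}

We will need to extend twists to thickenings. Serre vanishing disposes of obstructions in higher cohomology, but there could also be obstructions in $H^0\otimes\Lambda_+^2$. The following device removes those.

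\begin{notation}\label{parabolic}
Let $\mathcal S\subset\cO^5$ be the tautological bundle on $\Gr$. Let $\fp\subset\Mat_5(\cO)$ be the subbundle of endomorphisms preserving $\mathcal S$. Let $\fu\subset\fp$ consist of those which kill $\mathcal S$ and have image in $\mathcal S$. It is an ideal of $\fp$ with $\fu^2=0$.

Given $\varphi:Z\la\Gr$, we use the same letters for the pullbacks. For a coherent sheaf $\cI$ on $Z$ put
\[
\fg(\cI)=\big[C^\bullet(Z,\fp\otimes\cI)\otimes\Lambda_+^{\le0}\big]\oplus\big[C^\bullet(Z,\fu\otimes\cI)\otimes\Lambda_+^1\big].
\]
This is a subcomplex of $C^\bullet(Z,\cI)\otimes\Mat_5(\Lambda_+)$, and is exact in $\cI$. Because $\fu^2=0$, the complex $\fg(\fn)$ is closed under multiplication. A twist is \emph{adapted to $\varphi$} if it lies in $\fg(\fn)$.
\end{notation}

\begin{lemma}\label{obstr}
Let $\cI\subset\fn_Z$ be an ideal with $\cI\fn_Z=0$, and let $\bar\xi$ be an adapted twist on $V(\cI)$. Choose a preimage $\xi'\in\fg(\fn_Z)$ of degree $1$. Then $d\xi'+\xi'^2$ is a cocycle in $\fg(\cI)$, and if its class vanishes then $\bar\xi$ extends to an adapted twist on $Z$. This is always the case if $\fp\otimes\cI$ and $\fu\otimes\cI$ have no higher cohomology.
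\end{lemma}

\begin{proof}
The element $c=d\xi'+\xi'^2$ lies in $\fg(\cI)$, which annihilates $\fg(\fn_Z)$ on both sides. So $dc=c\xi'-\xi'c=0$, and if $c=dc'$ with $c'\in\fg(\cI)$ then $\xi'-c'$ is a twist. Finally
\[
H^2\big(\fg(\cI)\big)=\big[H^1(\fu\otimes\cI)\otimes\Lambda^1_+\big]\oplus\bigoplus_{j\le0}H^{2-j}(\fp\otimes\cI)\otimes\Lambda_+^j.\qedhere
\]
\end{proof}

\section{From thin schemes to rational singularities}

\begin{lemma}\label{cut}
Let $T$ be a thin projective scheme, $\varphi:T\la\Gr$ a morphism, and $n\ge4$. There is a smooth projective variety $V$ of dimension $n$, an effective divisor $E\subset V$ with snc support, and a morphism $p:E\la T$, such that $\R p_*\cO_E=\cO_T$ and $\varphi p$ extends to $V$.
\end{lemma}

\begin{proof}
Embed $T$ in $\mathbf P=\Gr\times\PP^M$ over $\Gr$, with $N=\dim\mathbf P$ large. Let $\cI$ be its ideal. Any two embeddings of an analytic germ in $\CC^N$ are equivalent, so locally $\cI$ is obtained from an ideal as in Definition~\ref{thin} by adjoining new variables. Hence $\cI$ itself is locally as in that definition, with $e=N$. Let $\mu:\widetilde{\mathbf P}\la\mathbf P$ be a projective log resolution, with $\cI\cO=\cO(-\widetilde E)$. We claim that
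\begin{equation}\label{two}
\R\mu_*\cO(-\widetilde E)=\cI,\qquad\qquad\R\mu_*\cO(j\widetilde E)=\cO_{\mathbf P}\quad\text{for }0\le j\le N-4.
\end{equation}

The first claim is analytically local and independent of the resolution, so we may use a toric one. There $\cO(-\widetilde E)$ is globally generated, and has no higher direct images by Demazure vanishing~\cite[Theorem~9.2.3]{CLS}. Its direct image is the integral closure of $\cI$, which is $\cI$.

For the second claim, let $m_1,\dots,m_{N-4},m'$ be the exponent vectors of the monomials of Definition~\ref{thin}(ii), with the $m_i$ squarefree. For small $\epsilon>0$ all entries of $\sum m_i+\epsilon m'$ are at most $1$. Hence $(1,\dots,1)$ is in the interior of $j$ times the Newton polyhedron for $0<j\le N-4$. By Howald's theorem the multiplier ideal of $\cI^j$ is then trivial, and local vanishing gives $\R\mu_*\cO(K_{\widetilde{\mathbf P}/\mathbf P}-j\widetilde E)=\cO_{\mathbf P}$; see \cite[Theorems~9.3.27 and 9.4.1]{Laz}. Grothendieck duality turns this into the claim.

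The inclusions $\cO((j-1)\widetilde E)\subset\cO(j\widetilde E)$, for $1\le j\le N-4$, induce endomorphisms of $\cO_{\mathbf P}$ which are invertible off $T$, hence everywhere. Thus \eqref{two} gives
\begin{equation}\label{three}
\R\mu_*\cO_{\widetilde E}=\cO_T,\qquad\qquad\R\mu_*\cO_{\widetilde E}(j\widetilde E)=0\quad\text{for }1\le j\le N-4.
\end{equation}

Choose an ample $H$ on $\mathbf P$ so that $|\mu^*H-\widetilde E|$ is free and defines a generically finite map. Let $V$ be the intersection of $N-n$ general members, and put $E=\widetilde E\cap V$. By Bertini $V$ is smooth and irreducible, and $E$ has snc support. The Koszul complex resolves $\cO_E$ by $\cO_{\widetilde E}$ followed by sums of the sheaves $\cO_{\widetilde E}(j\widetilde E-j\mu^*H)$, with $1\le j\le N-n\le N-4$. By \eqref{three} and the projection formula, $\R\mu_*\cO_E=\cO_T$. The map $\varphi p$ extends because $V$ maps to $\mathbf P$.
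\end{proof}

\begin{lemma}\label{cone}
Let $V$ be a smooth projective variety and $E$ a connected effective divisor with snc support, such that $H^{>0}(\cO_E)=0$. Let $\cA$ be a sufficiently high power of an ample line bundle. There is a variety $Y$ with rational singularities, and a birational morphism $Y\la V$, such that
\begin{ro}
\item $E$ lifts to a Cartier divisor on $Y$ with conormal bundle $\cA|_E$, and $Y\setminus E$ is smooth;
\item $X=\Spec H^0(\cO_Y)$ is a variety with rational singularities;
\item $Y\la X$ is projective, takes $E$ to a point $x$, and takes $Y\setminus E$ isomorphically to $X\setminus\{x\}$.
\end{ro}
\end{lemma}

\begin{proof}
We may assume that $\cA$ and $\cA(E)$ are very ample, and that $\cA^a$ and $\cA^a(-E)$ have no higher cohomology for $a\ge1$. Let $\tau\in H^0(\cO(E))$ define $E$, and let $s\in H^0(\cA(E))$ be general. On $\Spec_V\Sym\cA$ let $\zeta$ be the tautological section of $\cA^{-1}$. Define $Y$ by the equation $s\zeta=\tau$.

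Over $\{s\ne0\}$ the map $Y\la V$ is an isomorphism. Near a point with $s=0$ the equation reads $s\zeta=x_1^{a_1}\cdots x_l^{a_l}$, where $s,x_1,\dots,x_l$ are part of a coordinate system on $V$. This defines a normal toric variety, smooth where $\zeta\ne0$, in which $\{s\neq0\}$ is dense. So $Y$ is a variety with rational singularities. The divisor $\{\zeta=0\}$ on $Y$ is $E$, and (i) follows.

The zero section of $\Spec_V\Sym\cA$ is contracted by a projective morphism to an affine cone, which is an isomorphism elsewhere. Stein factorization gives (iii), and shows that $X$ is a normal variety. Pushing forward to $V$, the ideal $\cI$ of $E$ in $Y$ has the presentation
\[
0\la\bigoplus_{a\ge1}\cA^a(-E)\xrightarrow{\ s\zeta-\tau\ }\bigoplus_{a\ge1}\cA^a\la\cI\la0.
\]
Hence $H^{>0}(\cI)=0$, and so $H^{>0}(\cO_Y)=0$. Since $Y$ has rational singularities, this proves (ii).
\end{proof}

The two lemmas prove Theorem~\ref{realize}. They also reduce Theorem~\ref{main} to a question about thin schemes.

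\begin{prop}\label{reduction}
Let $T$ be a connected, thin projective scheme with $H^{>0}(\cO_T)=0$. Suppose given $\varphi:T\la\Gr$, a twist $\xi$ adapted to $\varphi$, and a negligible morphism $f$ in $\Db(T)$ with $\Psi_\xi(f)\ne0$. Then Theorem~\ref{main} holds.
\end{prop}

\begin{proof}
Fix $n\ge4$ and apply Lemma~\ref{cut}. By Lemmas~\ref{lift} and \ref{psi}(ii) there is a negligible $f_E$ in $\Db(E)$ with $\Psi_{p^*\xi}(f_E)\ne0$. Next apply Lemma~\ref{cone}, taking $\cA$ so ample that the sheaves
\[
\cI_{a,j}=(\fn_E^j/\fn_E^{j+1})\otimes\cA^a,\qquad a\ge1,\ j\ge0,
\]
have no higher cohomology after tensoring with $\fp$ or $\fu$. The variety $Y$ maps to $\Gr$ through $V$. Each thickening $mE\subset Y$ is reached from $E$ by finitely many extensions whose ideals are of the form $\cI_{a,j}$, and these ideals are killed by the nilradical. By Lemma~\ref{obstr}, $p^*\xi$ extends to a twist $\xi_m$ on $mE$.

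View $f_E$ as a negligible morphism on $Y$. Suppose it factors through some $G_0$ with $H^*(Y,G_0)=0$. By Lemma~\ref{cone}(iii), $G_0$ is supported on $E$. The complexes supported on $E$ form the bounded derived category of the coherent sheaves supported on $E$, see \cite[\S2]{Orlov}. Therefore the factorization comes from one in $\Db(mE)$, for some $m$. By Lemma~\ref{psi} we get $\Psi_{p^*\xi}(f_E)=\Psi_{\xi_m}(f_E)=0$, a contradiction.

So $f_E$ is persistent on $Y$. Lemma~\ref{anyres} and Remark~\ref{enough} now give Theorem~\ref{main}(ii). In particular $X$ is not smooth, and $x$ is its only singular point.
\end{proof}

\section{A three-dimensional simplicial complex}\label{Stop}

In this section and the next we fix a finite nonempty set $\Omega$ and two maps $v,w:\Omega\la\Omega$. They will be specified in \S\ref{Send}. Put $I=\Omega\times\{0,1,2\}$, and extend $w$ to $I$ by $w(r,j)=w(r)$.

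\begin{construction}\label{CW}
Let $M=\mathbb{RP}^3\#\mathbb{RP}^3\#\mathbb{RP}^3$, with base point $*$. It is an oriented rational homology sphere. Its fundamental group is the free product of three groups of order two, with generators $g_0,g_1,g_2$. Let $L$ be the rank one rational local system on which every $g_j$ acts by $-1$. Then $L\otimes L$ is trivial.

The group $H^1(M,*;L)$ of crossed homomorphisms has a basis $\alpha_0,\alpha_1,\alpha_2$ dual to the loops $g_j$. The group $H^1(M;L)$ is its quotient by $\alpha_0+\alpha_1+\alpha_2$. By Poincar\'e duality $H^3(M;L)=0$, and $H^2(M;L)$ has a basis $y',y''$ such that, in $H^3(M;\QQ)$,
\[
\alpha_1y'\ne0,\qquad\alpha_2y''\ne0,\qquad\alpha_1y''=\alpha_2y'=0.
\]
Since $H_2(\pi_1M;L)=0$, the Hurewicz map $\pi_2(M)\otimes\QQ\la H_2(M;L)$ is onto. After rescaling $y'$ and $y''$, the dual basis is therefore represented by spheres $\sigma',\sigma''\in\pi_2(M)$.

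Let $K_2=\bigvee_{r\in\Omega}M_r$ be a wedge of copies of $M$. Form $K_1$ by attaching, for each $r$, a 3-cell along $\sigma'_r-\sigma''_{v(r)}$. The local system extends to $K_1$. For $i=(r,j)\in I$, let $\gamma_i$ be the loop $g_j$ in $M_r$, and put $\sigma_i=\sigma''_{w(i)}$. The attaching spheres are linearly independent in $H_2(K_2;L)$, and we read off the following.
\begin{ro}
\item $H^*(K_1,*;L)$ lives in degrees $1$ and $2$. In degree $1$ it has a basis $\{\alpha_i\}_{i\in I}$ dual to the $\gamma_i$. In degree $2$ it has a basis $\{y_r\}_{r\in\Omega}$ dual to the $\sigma''_r$.
\item $H^*(K_2,*;\QQ)$ lives in degree $3$, with basis the orientation classes $[M_r]$.
\item Put $\kappa=\sum_r\alpha_{(r,2)}$ and restrict to $K_2$. Then $\kappa y_r$ and $\alpha_{(r,1)}y_{v(r)}$ are nonzero multiples of $[M_r]$, while $\alpha_{(r,1)}y_{r'}=0$ for $r'\ne v(r)$.
\end{ro}
\end{construction}

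\begin{lemma}\label{simp}
There is a finite 3-dimensional simplicial complex $\Sigma_1$, with full subcomplexes $\Sigma_2$ and $\sB$, such that
\begin{ro}
\item $\Sigma_2$ triangulates $K_2$, and the identity of $K_2$ extends to a homotopy equivalence $\Sigma_1\la K_1$.
\item $\sB$ is a cone with apex $*$, and meets $\Sigma_2$ only in $*$. No edge joins a vertex of $\sB$ other than $*$ to a vertex of $\Sigma_2$ other than $*$.
\item For each $i\in I$ there are a vertex $x\notin\Sigma_2\cup\sB$ and vertices $b_1,\dots,b_5\ne*$ of $\sB$, all distinct as $i$ varies, with the following property. The complex $\Sigma_1$ contains the cone with apex $x$ over the 4-cycle $b_1b_2b_3b_4$, and the path $b_1xb_5$. In $H_*(\Sigma_1,\sB;L)=H_*(K_1,*;L)$ these represent $\pm\sigma_i$ and $\pm\gamma_i$.
\item The full subcomplex $\Delta_1$ on the vertices outside $\sB$ has $H_3(\Delta_1;\QQ)=0$.
\end{ro}
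\end{lemma}

\begin{proof}
To attach a cell to a simplicial complex, we take the simplicial mapping cylinder of a simplicial approximation to the attaching map~\cite[\S2.C]{Hatcher}, and cone off its free end from a new apex. The old complex remains a full subcomplex.

Triangulate $K_2$ with $*$ as a vertex. For each $i$ let $\Xi_i$ be the suspension, with poles $*$ and $x$, of the disjoint union of a 4-cycle $b_1b_2b_3b_4$ and a point $b_5$. It is homotopy equivalent to $S^2\vee S^1$. Wedge the $\Xi_i$ to $\Sigma_2$ at $*$. For each $i$ attach a 3-cell identifying the 2-sphere of $\Xi_i$ with $\sigma_i$, and a 2-cell identifying the loop $*b_1xb_5*$ with $\gamma_i$. Attach also the 3-cells of $K_1$.

Finally, for the apex $o$ of each 3-cell, add an edge from $*$ to $o$. Cancel it by a 2-cell, attached along this edge followed by an old path from $o$ to $*$. Call the result $\Sigma_1$, and let $\sB$ be the full subcomplex on $*$, the vertices $b_j$ and the vertices $o$. Then (i), (ii) and (iii) hold.

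A 3-cycle avoiding the vertices $o$ lies in the union of $\Sigma_2\vee\bigvee\Xi_i$ with the mapping cylinders of the 3-cells. This union deformation retracts to $\Sigma_2\vee\bigvee\Xi_i$. As there are no 4-simplices, the cycle is a combination of the fundamental cycles of the $M_r$. If it also avoids $*$ it is zero. This proves (iv).
\end{proof}

\begin{construction}\label{Sigma}
Attach 1-cells and 2-cells to $\Delta_1$ to make it simply connected. Then attach 3-cells along spheres forming a basis of rational $H_2$. By Lemma~\ref{simp}(iv) the resulting complex $\Delta$ is $\QQ$-acyclic.

Take $\Sigma_1\cup_{\Delta_1}\Delta$. For each $i\in I$, with $x,b_1,\dots,b_5$ as in Lemma~\ref{simp}(iii), add three new vertices $h,q,q'$ and seven 3-simplices: the four simplices $\{x,q,b,b'\}$, where $bb'$ is an edge of the 4-cycle, and
\[
\{x,q,h,b_1\},\qquad\{x,q',h,b_1\},\qquad\{x,q',h,b_5\}.
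\]
Call the result $\Sigma$. It contains $\Sigma_1$ and $\Delta$ as full subcomplexes.
\end{construction}

\section{The thin scheme $T$}\label{ST}

The scheme $T$ will be glued from a main piece $T_F$ and, for each $i\in I$, a piece $T_{U_i}$ joined to $T_F$ by a cylinder $W_i$. The main piece supplies the identities in $H^3$, and the $T_{U_i}$ supply those in $H^2$. The cylinders give the map to $\Gr$ room to move.

\begin{reminder}\label{kollar}
By Koll\'ar~\cite[Theorem~1]{Kollar14}, every finite simplicial complex of dimension at most $3$ is the dual complex of an snc divisor, with rational strata, in a smooth projective fourfold. Apply this to $\Sigma$. We get divisors $H_a$, indexed by the vertices. The intersection $H_\delta=\bigcap_{a\in\delta}H_a$ is a smooth rational variety if $\delta$ is a simplex, and is empty otherwise. Put
\[
F=\bigcup_{a\in\Delta}H_a,\qquad F_j=\bigcup_{a\in\Sigma_j,\ a\notin\sB}H_a,\qquad B=\bigcup_{b\in\sB}H_b.
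\]
Thus $F\supset F_1\supset F_2$. The local system $L$ defines a line bundle on $F_1\cup B$, trivial on each component and glued by signs. We still call it $L$, and set
\[
\cL_F=L(-B)|_{F_1},\qquad\cJ_F=\cO_{F_2}(-H_*).
\]
By Lemma~\ref{simp}(ii) the only component of $B$ meeting $F_2$ is $H_*$. So there is a multiplication $\cL_F\otimes\cL_F\la\cO_{F_2}(-2H_*)\subset\cJ_F$.

The sheaf $\cL_F$ has a Mayer--Vietoris resolution by the sheaves $L|_{H_\delta}$, where $\delta$ runs over the simplices of $\Sigma_1$ not in $\sB$. These sheaves have no higher cohomology, and their sections are the relative simplicial cochains. The same applies to $\cJ_F$ and $\cO_F$. With complex coefficients, we obtain
\[
H^*(\cL_F)=H^*(K_1,*;L),\qquad H^*(\cJ_F)=H^*(K_2,*),\qquad H^*(\cO_F)=\CC.
\]
These identifications respect products, because the Alexander--Whitney formula makes the resolutions multiplicative.
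\end{reminder}

\begin{construction}[The main piece]\label{TF}
Let $\cL_0=\cL_F(H_*)$. The image of $\kappa$ in $H^1(F_1,\cL_0)$ defines an extension $0\to\cL_0\to\mathcal V\to\cO_{F_1}\to0$. Let $\Pi=\Proj\Sym\mathcal V$. It is a $\PP^1$-bundle over $F_1$, and the quotient $\cO_{F_1}$ gives a section with conormal bundle $\cL_0$. Glue $\Pi$ to $F$ along this section. The result is projective, since $\cO_\Pi(1)$ is trivial on the section. Inside it, let $T_F$ be the scheme-theoretic union of
\begin{ro}
\item $F$;
\item the first-order neighbourhood of the section in $\Pi$;
\item the second-order neighbourhood of the section in $\Pi|_{F_2}$;
\item the whole of $\Pi|_{F_1\cap H_*}$.
\end{ro}
The reduced scheme is the union of (i) and (iv), and its structure sheaf has cohomology $H^*(\cO_F)=\CC$.

Let $t$ be a local fibre coordinate vanishing on the section. The nilpotent functions on $T_F$ are the $f_1t+f_2t^2$, with $f_1\in\cO_{F_1}(-H_*)$ and $f_2\in\cO_{F_2}(-H_*)$. Since $\cL_0^2$ is trivial on $F_2$, we get an exact sequence
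\[
0\la\cJ_F\la\fn_{T_F}\la\cL_F\la0,
\]
and the induced multiplication is that of Reminder~\ref{kollar}. Changing the local splitting of $\mathcal V$ by $c$ replaces $t$ by $t/(1+ct)=t-ct^2+\cdots$. Hence the connecting homomorphism of this sequence is multiplication by $\pm\kappa$.
\end{construction}

\begin{construction}[The gluing loci]\label{port}
Fix $i\in I$, and omit it from the notation. With the vertices of Construction~\ref{Sigma} put
\[
S=H_{\{x,q\}},\qquad D=H_{\{x,h,b_1\}},\qquad D'=H_{\{x,h,q'\}}.
\]
The surface $S$ and the curve $D'$ are disjoint, and the curve $D$ meets each of them in one point. All three avoid $H_*$ and every component of $F$ other than $H_x$. Near them $T_F$ is therefore $\Spec(\cO_{H_x}\oplus\cL_F)$.

The divisor $B$ cuts out on $S$ a cycle of four smooth rational curves $C_j=S\cap H_{b_j}$, and the point $c=S\cap D$ lies on $C_1$. On $D'$ it cuts out two points. So the restrictions of $\cL_F$ are
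\[
\cL_S=\cO_S(-C_1-C_2-C_3-C_4),\qquad\cL_{D'}=\cO_{\PP^1}(-2).
\]
Their cohomology is one-dimensional, in degrees $2$ and $1$ respectively. Restricting the Mayer--Vietoris resolution to $S$ and to $D'$ gives the relative cochains of the cone and the path in Lemma~\ref{simp}(iii). Thus
\begin{equation}\label{eval}
\begin{array}{l}
H^2(\cL_F)\la H^2(\cL_S)\ \text{ is evaluation on }\sigma_i,\\[2pt]
H^1(\cL_F)\la H^1(\cL_{D'})\ \text{ is evaluation on }\gamma_i.
\end{array}
\end{equation}
Define a closed subscheme of $T_F$ by
\[
P=\Spec(\cO_S\oplus\cL_S)\ \cup\ D\ \cup\ \Spec(\cO_{D'}\oplus\cL_{D'}).
\]
Its three parts are joined at two reduced points, and $\fn_P=\cL_S\oplus\cL_{D'}$. The $P_i$, for different $i$, are disjoint.
\end{construction}

\begin{construction}[The pieces $T_U$]\label{TU}
Keep the notation, and let $\cM=\cO_S(-C_2-C_4)$. As $C_1$ and $C_3$ are disjoint there is an exact sequence
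\begin{equation}\label{Q}
0\la\cL_S\la\cQ\la\cM\la0,\qquad\cQ=\cM(-C_1)\oplus\cM(-C_3).
\end{equation}
Each summand of $\cQ$ is the ideal of a chain of rational curves on a rational surface, and has no cohomology. Hence $\cM$ has cohomology only in degree $1$, and the maps $H^1(\cM)\to H^2(\cL_S)$ and $H^1(\cM)\to H^1(\cM|_{C_1})$ are isomorphisms.

Let $U=\Proj_S\Sym(\cL_S\oplus\cO_S\theta)$. Let $S_0$ and $S_\infty$ be the sections given by the quotients $\cL_S$ and $\cO_S\theta$. The sheaf $\cN=\cO_U(2)|_{2S_\infty}$ has direct image $\cO_S\theta^2\oplus\cL_S\theta$ on $S$. The summand $\cL_S\theta$ is an $\cO_U$-submodule, and is a sheaf on $S_\infty$. Regard \eqref{Q} as a sequence on $S_\infty$, and push it out along $\cL_S\cong\cL_S\theta\subset\cN$ to obtain
\[
0\la\cN\la\widetilde\cN\la\cM\la0.
\]
Define $T_U=\Spec_U\big(\cO_U\oplus\cO_U(1)\oplus\widetilde\cN\big)$. The only nonzero product among the last two summands is $\cO_U(1)\otimes\cO_U(1)\to\cN\subset\widetilde\cN$. Near a point of $S_\infty$, with $z$ the fibre coordinate of $U$ and $u$ a local generator of $\cM$ lifted to $\cQ$, the structure sheaf is
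\begin{equation}\label{model}
\cO_S[z,\theta,u]\big/(\theta^3,\ z^2\theta^2,\ zu,\ \theta u,\ u^2).
\end{equation}

Put $\cL_U=\fn_{T_U}/\cN=\cO_U(1)\oplus\cM$. The nonzero cohomology groups of $\cL_U$ and $\cN$ are
\begin{gather*}
H^0(\cL_U)=\CC\theta,\qquad H^1(\cL_U)=H^1(\cM),\qquad H^2(\cL_U)=H^2(\cL_S),\\
H^0(\cN)=\CC\theta^2,\qquad H^2(\cN)=H^2(\cL_S)\,\theta.
\end{gather*}
The connecting map $H^1(\cL_U)\to H^2(\cN)$ is an isomorphism, and so is multiplication by $\theta$ from $H^2(\cL_U)$ to $H^2(\cN)$. All products with $H^1(\cL_U)$ are zero.

Now embed $P$ in $T_U$. Send $\Spec(\cO_S\oplus\cL_S)$ to $\Spec(\cO_{S_0}\oplus\cO_U(1)|_{S_0})$. Send $D$ to the reduced fibre of $U$ over $c$, with its two marked points going to $S_0$ and $S_\infty$. Send $\Spec(\cO_{D'}\oplus\cL_{D'})$ to $\Spec(\cO_{C_1}\oplus\cM|_{C_1})$, on the copy of $C_1$ in $S_\infty$, with $D\cap D'$ going to the point over $c$. This is possible because both line bundles are $\cO_{\PP^1}(-2)$. The restriction $\fn_{T_U}\to\fn_P$ is onto and kills $\cN$. The induced map $\cL_U\to\fn_P$ kills the section $\theta$ and is an isomorphism on $H^{>0}$.
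\end{construction}

\begin{construction}[Gluing]\label{glue}
Let $\Gamma$ be two projective lines meeting at a node, with smooth points $0$ and $\infty$ marked, one on each line. Choose two smooth points of $P_\red$, one on $D$ and one on $D'$. Let $P'\subset P$ be their preimage under the retraction $P\to P_\red$. Let $W$ be the blow-up of $P\times\Gamma$ along $P'\times\{0,\infty\}$. (The blow-up serves only to make $T$ projective.)

The strict transforms of $P\times0$ and $P\times\infty$ are copies of $P$, which we call the \emph{ends} of $W$. Near an end, $W$ is locally $P\times\Af^1$. We have only blown up points on smooth surfaces, and pulled back the thickening. So restriction to either end induces isomorphisms $H^*(\fn_W)\cong H^*(\fn_P)$ and $H^*(\cO_{W_\red})\cong H^*(\cO_{P_\red})=\CC$.

For every $i\in I$ glue the end $0$ of $W_i$ to $P_i\subset T_F$, and the end $\infty$ to $P_i\subset T_{U_i}$. The result is a connected proper scheme $T$; see \cite{Ferrand} for such gluings. We write $Z_i=W_i\cup T_{U_i}$.

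The sheaves $\cJ_F$ and $\cN_i$ restrict to zero on the gluing loci. Hence
\[
\cJ=\cJ_F\oplus\bigoplus_{i\in I}\cN_i
\]
is an ideal of $\cO_T$, and it satisfies $\fn_T^2\subset\cJ$ and $\fn_T\cJ=0$. The quotient $\cL=\fn_T/\cJ$ is the fibre product of $\cL_F$, the $\fn_{W_i}$ and the $\cL_{U_i}$ over the $\fn_{P_i}$. A section of $\cL$ \emph{vanishes on a piece} if its component on that piece is zero. We have a connecting map $\partial:H^j(\cL)\to H^{j+1}(\cJ)$ and a product $H^*(\cL)\otimes H^*(\cL)\to H^*(\cJ)$.
\end{construction}

From now on we identify $r\in\Omega$ with $(r,1)\in I$.

\begin{prop}\label{cohT}
We have $H^{>0}(\fn_T)=H^{>0}(\cO_T)=0$. For $r\in\Omega$ there are classes $\theta_r\in H^0(\cL)$, $a_r\in H^1(\cL)$ and $y_r\in H^2(\cL)$ with the following properties.
\begin{ro}
\item $\partial\theta_r=0$, \ $\partial a_r=\theta_ry_{w(r)}$ \ and \ $\partial y_r=a_ry_{v(r)}$.
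\item Apart from those in \textup{(i)} and the $\theta_r^2$, all products of two of these classes vanish.
\item The section $\theta_r$ vanishes on every piece except $T_{U_r}$. The class $a_r$ comes from the subsheaf of sections vanishing on all $Z_i$ with $i\ne r$. The class $y_r$ comes from the subsheaf of sections vanishing on all $Z_i$ with $w(i)\ne r$.
\item The image of $y_r$ in $H^2(\cL_{S_i})$ is nonzero if and only if $r=w(i)$.
\end{ro}
\end{prop}

\begin{proof}
The nilradical of each piece surjects onto that of its gluing loci. So $T_\red$ is glued from the reduced pieces, and Mayer--Vietoris gives $H^*(\cO_{T_\red})=\CC$. Let $\cL_{Z_i}$ be the fibre product of $\fn_{W_i}$ and $\cL_{U_i}$. In positive degrees Mayer--Vietoris also gives isomorphisms
\[
H^j(\cL)\cong H^j(\cL_F),\qquad\qquad H^j(\cL_{Z_i})\cong H^j(\cL_{U_i})\cong H^j(\fn_{P_i}).
\]
Thus $H^{>0}(\cL)$ has the basis $\alpha_i$, $y_r$ of Construction~\ref{CW}(i). By \eqref{eval}, the only basis elements with nonzero image in $H^*(\cL_{Z_i})$ are $\alpha_i$ and $y_{w(i)}$. On the other side
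\[
H^1(\cJ)=0,\qquad H^2(\cJ)=\bigoplus_{i\in I}H^2(\cN_i),\qquad H^3(\cJ)=\bigoplus_{r\in\Omega}\CC\,[M_r].
\]
Connecting maps and products can be computed piece by piece. By Construction~\ref{TU}, $\partial\alpha_i$ spans $H^2(\cN_i)$. By Constructions~\ref{TF} and \ref{CW}(iii), $\partial y_r=\pm\kappa y_r$ spans $\CC\,[M_r]$. Hence $\partial$ is bijective on $H^{>0}(\cL)$, and $H^{>0}(\fn_T)=0$. It follows that $H^{>0}(\cO_T)=0$.

Both $\partial y_r$ and $\alpha_ry_{v(r)}$ span $\CC\,[M_r]$. So a nonzero multiple $a_r$ of $\alpha_r$ satisfies $\partial y_r=a_ry_{v(r)}$. Extend the section $\theta$ of $\cL_{U_r}$ by zero. Both $\partial a_r$ and $\theta y_{w(r)}$ span $H^2(\cN_r)$, so a multiple $\theta_r$ of $\theta$ satisfies $\partial a_r=\theta_ry_{w(r)}$. This gives (i). Parts (iii) and (iv) follow from the description of the images in $H^*(\cL_{Z_i})$, since $\cL\to\bigoplus_i\cL_{Z_i}$ is onto.

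As for (ii), the products $\theta a$ and $yy$ lie in groups that vanish. The products $aa$ vanish on each $T_{U_i}$ by Construction~\ref{TU}. The products $\theta_r\theta_{r'}$ and $\theta_ry_{r'}$ are computed on $T_{U_r}$, where (iii) applies. The products $ay$ are given by Construction~\ref{CW}(iii).
\end{proof}

\begin{lemma}\label{isthin}
The scheme $T$ is thin.
\end{lemma}

\begin{proof}
Integrally closed monomial ideals are stable under intersection, and under adjoining new variables to the ring or to the ideal. They include the ideals generated by some variables and a power of one more. They also include the ideal in \eqref{model}: it is the intersection of $(\theta^2,u)$, of $(z,\theta,u^2)$, and of the ideal of monomials of weight at least $6$, where $z,\theta,u$ have weights $1,2,6$. Every local model below is a union of subschemes of these kinds, which gives Definition~\ref{thin}(i). We list the monomials required for (ii). Write $x_a$ for a local equation of $H_a$, and omit from each monomial the factors that are units.

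\emph{Points of $T_F$ off the gluing loci.} Use $e=5$, with four coordinates on the ambient fourfold and the fibre coordinate $t$. The ideal is an intersection of ideals $(x_a,t^j)$ with $j\le3$, and $(x_a,x_*)$. It contains $\prod_{a\in\Delta}x_a$ and $x_*t^3$.

\emph{Points of $T_U$ off $P$.} On $S_\infty$ use \eqref{model}, with $e=5$ and the monomials $zu$ and $\theta^3$. Elsewhere $T_U$ is locally $V(t^2)\subset\Af^4$.

\emph{Points of $W$ off the ends.} Locally $P\subset\Af^4$ is defined by an intersection of some of $(x_q,t^2)$, $(x_h,x_{b_1},t)$ and $(x_h,x_{q'},t^2)$. So its ideal contains $t^2$ and the squarefree monomial $g=x_qx_h$. For $P\times\Af^1\subset\Af^5$ use $g$ and $t^2$. Over the node $z_1z_2=0$ of $\Gamma$ we have $e=6$, and we add $z_1z_2$.

\emph{Points of an end.} If $T'$ is the piece $T_F$ or $T_U$ attached there, then locally $T=(T'\times0)\cup(P\times\Af^1)$. Let $z'$ be the coordinate on $\Af^1$. Away from $S_\infty$ the pair $P\subset T'$ is locally $P\subset V(t^2)\subset\Af^4$ as above. We have $e=5$, and use $z'g$ and $t^2$.

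On $S_\infty$ use \eqref{model}, with coordinates $s_1,s_2$ on $S$ in which $C_1=\{s_1=0\}$. Then $P$ is $V(s_1,z,\theta,u^2)$, together with $V(s_1,s_2,\theta,u)$ if the point lies over $c$. We have $e=6$, and use $z's_1$, $zu$ and $\theta^3$.
\end{proof}

\begin{lemma}\label{isproj}
The scheme $T$ is projective.
\end{lemma}

\begin{proof}
The logarithm gives $H^2(T,1+\fn_T)\cong H^2(\fn_T)=0$, so every line bundle on $T_\red$ extends to $T$. It therefore suffices to find ample line bundles on the reduced pieces which are isomorphic on the gluing loci. Note that a line bundle on $P_\red$ is determined by its restriction to $S$ and its degrees on $D$ and $D'$.

Take an ample $\cA$ on $(T_F)_\red$. After replacing it by a power, the pullback of $\cA|_S$ to $U$, twisted by $\cO(S_\infty)$, is ample for every $i$. It restricts to $\cA|_S$ on $S_0$. So at the two ends of $W_\red$ we have ample bundles which agree on $S$.

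Choose a third bundle on $P_\red$ which agrees with them on $S$, and has strictly larger degrees on $D$ and $D'$. Take its exterior product with a bundle of large degree on both components of $\Gamma$, and pull back to $W_\red$. Subtract the positive multiples of the four exceptional curves that give the prescribed degrees at the ends. The result is ample on every component. Indeed, on $\PP^1\times\PP^1$ blown up at a point, the class of bidegree $(d_1,d_2)$ minus $m$ times the exceptional curve is ample when $0<m<\min(d_1,d_2)$.
\end{proof}

\section{The twist on $T$, and the proof of the main theorem}\label{Send}

\begin{construction}\label{table}
Let $\Omega$ consist of the twelve symbols $(\pm,j,l)$, where $j\ne l$ belong to $\{1,2,3\}$. Write $m$ for the third element of $\{1,2,3\}$. With $\lambda,\rho,\eta$ as in Lemma~\ref{ring}, define $v$, $w$, and matrices $\sT_r,\sA_r,\sY_r\in\Mat_5(\Lambda_+)$ of degrees $1,0,-1$, by the table
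\[
\begin{array}{c|ccccc}
r&v(r)&w(r)&\sT_r&\sA_r&\sY_r\\ \hline
(+,j,l)&(-,j,m)&(+,m,j)&-\rho\,e_{jl}&\eta\rho\,e_{ml}&\eta\,e_{jl}\\
(-,j,l)&(+,m,l)&(+,l,m)&\lambda\,e_{jl}&-\lambda\eta\,e_{jm}&\lambda\eta^2\,e_{jl}
\end{array}
\]
For every $r$ we have
\begin{equation}\label{rel}
\begin{gathered}
\sT_r^2=0,\qquad\sA_r+\sT_r\sY_{w(r)}+\sY_{w(r)}\sT_r=0,\\
\sY_r+\sA_r\sY_{v(r)}-\sY_{v(r)}\sA_r=0.
\end{gathered}
\end{equation}
Indeed, in the first row $\sY_{w(r)}\sT_r=-\sA_r$ and $\sY_{v(r)}\sA_r=\lambda\eta^3\rho\,e_{jl}=\sY_r$. In the second row $\sT_r\sY_{w(r)}=-\sA_r$ and $\sA_r\sY_{v(r)}=-\sY_r$. The products in the opposite order vanish because of the matrix units.
\end{construction}

\begin{construction}\label{phi}
Let $T$ be the scheme of \S\ref{ST} for this $\Omega,v,w$. We define $\varphi:T\la\Gr$. On $T_F$, and on $Z_i$ for $i\notin\Omega$, it is constant with value $\langle\be_4,\be_5\rangle$. This plane is killed by all the matrix units in the table.

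For $r\in\Omega$, the map on $W_r$ factors through $\Gamma$ as follows, and on $T_{U_r}$ it is constant.
\begin{ro}
\item If $r=(+,j,l)$, the first line of $\Gamma$ is the pencil of planes from $\langle\be_4,\be_5\rangle$ to $\langle\be_m,\be_5\rangle$. The second is the pencil from there to $\langle\be_m,\be_j\rangle$. The matrices $e_{mj}$ and $e_{ml}$ kill the planes of the first pencil, and have their image inside the planes of the second.
\item If $r=(-,j,l)$, the first line is the pencil from $\langle\be_4,\be_5\rangle$ to $\langle\be_j,\be_5\rangle$, and the second is contracted. All these planes are killed by $e_{lm}$ and $e_{jm}$.
\end{ro}
In both cases the matrix units occurring in $\sA_r$ and $\sY_{w(r)}$ are sections of $\fp$ over all of $Z_r$. The matrix unit $e_{jl}$ occurring in $\sT_r$ is a section of $\fu$ over $T_{U_r}$.
\end{construction}

\begin{prop}\label{exists}
There is a twist $\xi$ on $T$, adapted to $\varphi$, whose class in $H^*(\cL)\otimes\Mat_5(\Lambda_+)$ is
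\begin{equation}\label{class}
\sum_{r\in\Omega}\big(\theta_r\otimes\sT_r+a_r\otimes\sA_r+y_r\otimes\sY_r\big).
\end{equation}
\end{prop}

\begin{proof}
Represent $\theta_r,a_r,y_r$ by cocycles with values in the subsheaves of Proposition~\ref{cohT}(iii). Formula \eqref{class} then defines a cocycle $\bar\xi$ of degree $1$. Whether a section of $\Mat_5(\cL)$ lies in $\fp\otimes\cL$, or in $\fu\otimes\cL$, can be tested on each piece of $T$. On each piece, and for each term of \eqref{class}, either the subsheaf vanishes there or the matrix unit is a section of the required bundle, by Construction~\ref{phi}. So $\bar\xi\in\fg(\cL)$. As $\cL$ has square zero, $\bar\xi$ is an adapted twist on $V(\cJ)$.

Now apply Lemma~\ref{obstr} to the ideal $\cJ$. Each summand of $\cJ$ is a sheaf on a piece where $\varphi$ is constant. Therefore $\fg(\cJ)$ is a direct summand of the complex $C^\bullet(T,\cJ)\otimes\Mat_5(\Lambda_+)$, and the obstruction may be computed in $H^*(\cJ)\otimes\Mat_5(\Lambda_+)$. There it is $\partial[\bar\xi]+[\bar\xi]^2$. By Proposition~\ref{cohT}(i) and (ii) this equals
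\begin{multline*}
\sum_r\theta_r^2\otimes\sT_r^2+\sum_r\partial a_r\otimes\big(\sA_r+\sT_r\sY_{w(r)}+\sY_{w(r)}\sT_r\big)\\
+\sum_r\partial y_r\otimes\big(\sY_r+\sA_r\sY_{v(r)}-\sY_{v(r)}\sA_r\big),
\end{multline*}
which vanishes by \eqref{rel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The scheme $T$ is connected, thin and projective, with $H^{>0}(\cO_T)=0$; see Proposition~\ref{cohT} and Lemmas~\ref{isthin} and \ref{isproj}. Proposition~\ref{exists} provides an adapted twist $\xi$. By Proposition~\ref{reduction} it remains to find a negligible morphism not killed by $\Psi_\xi$.

Fix any $i\in I$ and write $S=S_i$. The closed subscheme $\Spec(\cO_S\oplus\cL_S)\subset T$ gives an exact sequence of $\cO_T$-modules
\[
0\la\cL_S\la\cO_S\oplus\cL_S\la\cO_S\la0,
\]
and hence a morphism $f:\cO_S\la\cL_S[1]$ in $\Db(T)$. The cohomology of $\cO_S$ is in degree $0$ and that of $\cL_S[1]$ is in degree $1$. So $f$ is negligible.

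Both $\cO_S$ and $\cL_S$ are killed by $\fn_T$. Hence $\Psi_\xi(\cO_S)=\Lambda^5$ and $\Psi_\xi(\cL_S)=H^2(\cL_S)\otimes\Lambda^5$. Up to sign $\Psi_\xi(f)$ is the connecting map between them. To compute it, lift the section $1$ of $\cO_S$ to the section $1$ of the middle term and apply $d+\xi$. This shows that it is multiplication by the image of \eqref{class} in $H^*(\cL_S)\otimes\Mat_5(\Lambda_+)$.

By Proposition~\ref{cohT}(iv), this image is a generator of $H^2(\cL_S)$ tensored with $\sY_{w(i)}$. By the table in Construction~\ref{table}, $\sY_{w(i)}$ is $\eta$ times a matrix unit. Since $\eta\ne0$, we conclude that $\Psi_\xi(f)\ne0$.
\end{proof}

\end{document}
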